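\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\Chow}{\mathsf{Chow}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\ts}{\tilde s}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\tw}{\tilde w}
\DeclareMathOperator{\Proj}{Proj}
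\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The GW/Pairs correspondence for families of 3-folds]{The Gromov-Witten/Pairs correspondence\\ for all families of 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pandharipande and Tseng proved the correspondence between the Gromov-Witten theory and the stable pairs theory of the universal local curve $\C^2\times\mathcal C\to\oM_{g,r}$. We prove the correspondence for every quasi-projective family of 3-folds with at worst double point degenerations, relative to a smooth divisor. No torus action and no positivity is assumed. The equality holds modulo rational equivalence on the relative Chow variety of 1-cycles, and so implies the families correspondence with primary insertions. The proof is an induction on the singularities of the 1-cycle, by weighted degenerations and localization. The only enumerative input is the correspondence for a fixed local curve.
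\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The universal local curve}
Let $\mathcal C\to\oM_{g,r}$ be the universal curve. Pandharipande and Tseng \cite{PTs} proved that four $(\C^*)^2$-equivariant theories agree in all genera after the substitution $-q=e^{iu}$. These are the Gromov-Witten theories of $\Hilb^n(\C^2)$ and $\Sym^n(\C^2)$, and the Gromov-Witten and stable pairs theories of the family
\begin{equation}\label{ulc}
\C^2\times\mathcal C\to\oM_{g,r}\,.
\end{equation}
The Hilbert scheme is compared directly with stable pairs, and the symmetric product with stable maps. The heart of their theorem is therefore a GW/Pairs correspondence for one family of 3-folds. Its proof rests on the classification of semisimple CohFTs. It needs the torus action, and it takes place in localized cohomology.

We prove the correspondence for all families, in Chow, without localization, and before push-forward to the base.

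\subsection{Families of 3-folds}\label{famdef}
A {\em family} is a flat quasi-projective morphism $\pi:X\to B$, together with a possibly empty divisor $D\subset X$, which is \'etale locally of the form $\Sigma\times\A^2\to B$. We write $w=(w_1,w_2)$ for the coordinates of $\A^2$. Three kinds of charts are allowed:
\begin{enumerate}
\item[$\bullet$] {\em interior}: $\Sigma=\A^1$ with coordinate $x$, and $D=\emptyset$,
\item[$\bullet$] {\em boundary}: $\Sigma=\A^1$ and $D=\{x=0\}$,
\item[$\bullet$] {\em double}: $\Sigma=\{xy=t\}$ for a function $t$ on $B$, and $D=\emptyset$.
\end{enumerate}
The family is {\em uniform} if its double locus is divided into open and closed pieces (locally on $B$, compatibly on overlaps) along each of which the charts have the same $t$, with $x$ and $y$ changing by mutually inverse units. This is the setting in which the expanded degenerations of J.~Li are defined. Smooth families, double point degenerations, and products of a surface with a family of pointed nodal curves are uniform.

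Let $\Chow(X/B)$ be the relative Chow variety of effective 1-cycles with proper support and fixed degree. Let $\kappa$ be the degree of $\omega_\pi(D)^{-1}$ on the cycle, and let $\mu$ be an ordered partition of the degree of $D$. Write $\overline M{}^\bullet_h(\pi,\mu)$ for the moduli space of genus $h$ relative stable maps to the fibers of $\pi$, with ordered contact points. Domains may be disconnected, but no connected component is contracted. Write $P_\chi(\pi)$ for the moduli space of relative stable pairs \cite{PT} of Euler characteristic $\chi$.

The boundary values of stable pairs lie in $\Hilb^{|\mu|}(D/B)$. We transfer them to the fiber power $D^{\ell(\mu)}$ by the Nakajima correspondence $\Gamma_\mu$, the locus of points $(p_i)$ and subschemes with cycle $\sum\mu_ip_i$. Put $\zeta^2=-q$. With the normalization of \cite{MNOP}, define
\begin{equation}\label{series}
\begin{split}
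\GW_\mu&=(-iu)^{\kappa+\ell(\mu)}\sum_h u^{2h-2}\,\big[\overline M{}^\bullet_h(\pi,\mu)\big]^{vir},\\
\PT_\mu&=\zeta^{-\kappa-|\mu|}\sum_\chi q^\chi\,\frac{1}{\prod_i\mu_i}\,\Gamma_\mu^*\big[P_\chi(\pi)\big]^{vir}.
\end{split}
\end{equation}
All classes here are pushed forward to $\Chow(X/B)\times_BD^{\ell(\mu)}$.

\subsection{The correspondence}
Let $A$ be a complex vector space. Two series in $A((u))$ and $A((\zeta))$ {\em match} if the second is the Laurent expansion of an element of $A\otimes\C(\zeta)$ which becomes the first after the substitution $\zeta=e^{iu/2}$. Matching thus includes rationality.

\begin{thm}\label{main}
For every uniform family of 3-folds over a pure dimensional Deligne-Mumford stack $B$, the series $\GW_\mu$ and $\PT_\mu$ match in
$$A_*\big(\Chow(X/B)\times_BD^{\ell(\mu)}\big)\otimes\C\,.$$
If a linear algebraic group acts on the family, they match in the equivariant Chow group.
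\end{thm}

Primary insertions are pulled back from the Chow variety in both theories, see \cite[Section 4.2]{MOOP} and \cite{Par}. Boundary insertions are pulled back from $D^{\ell(\mu)}$. Capping and pushing forward gives the following result.

\begin{cor}\label{primary}
For every projective uniform family over a nonsingular base $B$, the stable pairs series with primary insertions and arbitrary boundary conditions are rational, and the GW/Pairs correspondence for these series holds in $H^*(B)$.
\end{cor}

Theorem \ref{main} also allows any surface in place of $\C^2$ in \eqref{ulc}.

\begin{cor}\label{surface}
Let $S$ be a nonsingular quasi-projective surface. The cycle-valued GW/Pairs correspondence holds for
$S\times\mathcal C\to\oM_{g,r}$, relative to the marked fibers,
in all genera and all curve classes. It holds equivariantly for any linear algebraic group acting on $S$.
\end{cor}

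For $S=\C^2$, localization and passage to cohomology recover the 3-fold correspondence of \cite{PTs}. We do not treat descendent insertions or boundaries with corners.

\subsection{Earlier work}
The correspondence was conjectured in \cite{MNOP}, and for stable pairs in \cite{PT}. It was proven for local curves in \cite{BP,OP,MPT}, for toric 3-folds in \cite{MOOP}, for many complete intersections in \cite{PPix}, and for toric pairs in \cite{MR2}. An equality in the homology of the Chow variety of a single 3-fold was conjectured in \cite[Section 4.2]{MOOP}. The families conjecture is formulated in \cite{Pan}. Corollary \ref{primary} is its primary case.

The most general earlier result is due to Pardon \cite{Par}. He proved the primary correspondence in cohomology for smooth families without boundary whose fibers have nef anticanonical bundle. The relative families statement appears as a conjecture in \cite{ObP} even under such a positivity assumption. For $S\times\mathcal C$ with $S$ projective, Nesterov \cite{Ne} proved the correspondence in cohomology for the curve classes which project to zero in $S$. He asked whether wall-crossing could reduce all 3-folds to local curves. Our proof is a reduction of that kind.

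\subsection{Plan of proof}
The formal properties of the two theories are collected in Section \ref{secvir}. In Section \ref{secinv}, we attach to each 1-cycle an upper semicontinuous invariant $\I$ which measures its points of highest multiplicity. The proof is by induction on $\I$, for all families at once.

The difference of the two theories is supported, by induction, where $\I$ is maximal. In Section \ref{secdeg}, we degenerate the 3-fold by a weighted blow-up along the points of highest multiplicity. The degeneration carries a $\C^*$-action, and its locus of maximal $\I$ is proper over the product of the original locus with $\A^1$. Orbifold points appear, and they are removed in Section \ref{secuntw}. Localization then expresses the difference as a residue. In Section \ref{secproof}, we show that the residue vanishes, by a dimension count or by the two calculations of Section \ref{seccalc}.

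Several ideas are borrowed. From Pardon \cite{Par} we take the treatment of virtual classes as bivariant classes on spaces of 1-cycles, and the use of dimension counts there. Removing collisions by bubbling off the target is the method of Nesterov \cite{Ne}. The choice of weights is modeled on resolution by weighted blow-ups \cite{ATW,McQ}, and the localization argument on Atiyah and Bott \cite{AB}. Section \ref{secuntw} is in the spirit of the expansions of \cite{MR1}.

\section{Virtual classes}\label{secvir}

\subsection{Conventions}\label{conv}
The base of a family is now an Artin stack of finite type over $\C$ with affine stabilizers. Chow groups are those of Kresch \cite{Kr}, with complex coefficients. They admit push-forward along proper maps of Deligne-Mumford type \cite[Appendix B]{BS}. Every class is obtained from integral substacks of vector bundles by homotopy invariance and projective push-forward. Statements about operations on Chow groups may therefore be checked on fundamental classes of integral bases, and these bases may be blown up or resolved.

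Chow varieties are functorial only up to seminormalization \cite[I.3]{Kol}. This affects neither Chow groups nor properness.

\subsection{Transverse cycles}
The boundary and the double locus of a family are its {\em necks}. A double point has two {\em sides}, and every other point has one. A cycle in a fiber is {\em transverse} if it has no component in a neck and, at every double point, its intersection numbers with the neck on the two sides agree. Tangencies are allowed. Let
$$Z(X/B)\subset\Chow(X/B)$$
be the locally closed locus of transverse cycles. For $U\subset Z(X/B)$, let $U_\mu$ be the space of cycles $z\in U$ with points $p_i\in D$ satisfying $z\cdot D=\sum\mu_ip_i$. It is finite over $U$.

An {\em expansion} of $X$ is obtained by inserting chains of $\PP^1$-bundles along necks. Transverse cycles lift to expansions by inserting fibers. If $t=0$ along an open and closed part of the double locus, we may {\em cut} $X$ there: we normalize, and add the preimage of that part to the boundary.

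\begin{prop}\label{axioms}
For every family there are operations $\GW_\mu$ and $\PT_\mu$, whose coefficients are maps
$$A_d(B)\to A_{d+\vd}\big(Z(X/B)_\mu\big)\,,\qquad \vd=\kappa+\ell(\mu)\,.$$
For uniform families they are given by \eqref{series}, restricted to transverse cycles. They satisfy:
\begin{enumerate}
\item[(V1)] They commute with proper push-forward, flat pull-back, and Gysin pull-back in $B$.
\item[(V2)] They are compatible with restriction to open subsets of $X$, and are unchanged by expansions.
\item[(V3)] The operation of a disjoint union is the composition of the operations of its parts.
\item[(V4)] The classes of $X$ are obtained from those of a cut of $X$ by Gysin pull-back along the diagonals of the neck, finite push-forward, and a weighted sum over the partitions $\nu$ at the cut. The weights are the same constants in both theories.
\end{enumerate}
\end{prop}

\begin{proof}
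{\em Uniform families.} These are the standard foundations \cite{Li,LW,AF,ACFW}. The moduli spaces lie over the stack $\fE$ of expansions, which is flat over $B$, and the operations are virtual pull-backs \cite{Man}. Hence (V1) holds. The valuative arguments of \cite{Li,LW} take place along the support of the curve, so they give properness over the Chow variety. Restriction to open subsets is clear, and so is (V3) when the two parts are expanded independently.

Property (V4) is the degeneration formula on the level of cycles. For stable pairs, the diagonal of the Hilbert scheme is replaced by its Nakajima decomposition. This is an identity of top dimensional cycles on $\Hilb\times_{\Sym}\Hilb$ by \cite{dCM}, so it may be used over the Chow variety. In the normalization \eqref{series}, both weights equal $(-1)^{\ell(\nu)}\prod_i\nu_i/|\mathrm{Aut}(\nu)|$.

{\em Independence of choices.} Let $X_1$ and $X_2$ be uniform expansions of one family, possibly with different divisions of the necks into pieces. We compare them as in \cite[Section 5]{MR1} and \cite[Section 3.6]{Ran}. After a logarithmic blow-up of $\fE_1\times_B\fE_2$, the inserted components are totally ordered along each neck, so the two universal expansions have a common refinement. Consider the maps or pairs on the refinement which, for both $i=1$ and $i=2$, are obtained from stable objects for $X_i$ by inserting trivial cylinders.

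The stable expansion of $X_2$ is determined, piecewise linearly, by the positions of the components on which the object is not a trivial cylinder. The new moduli space is therefore the base change of the moduli space of $X_1$ along a subdivision of the stack of expansions labeled by discrete data. The same holds for $X_2$. Inserting trivial cylinders changes neither the cohomology of the logarithmic tangent bundle on the domain nor the traceless Ext complex of the pair. Subdivisions are proper and birational, so the virtual classes agree after push-forward \cite{Man}.

{\em General families.} Let $B$ be integral. Resolve $B$, and cut the necks on which $t$ vanishes identically, taking (V4) as the definition along them. After further blow-ups, every $t$ is a monomial in the equations $t_1,t_2,\ldots$ of the components of a simple normal crossings divisor. After extracting square roots, $t=\prod t_i^{2n_i}$. Subdivide each neck symmetrically, starting from each side with $n_1$ necks of parameter $t_1$, then $n_2$ necks of parameter $t_2$, and so on. The result is a uniform expansion with nonsingular total space, which we call a {\em regular model}. Define the classes by push-forward from a regular model.

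By the comparison above, the result is independent of the model and satisfies (V2) and (V3). The restriction of a regular model to a substack of the base is a uniform expansion of the restricted family. Hence (V1) and (V4) follow from the uniform case. In particular, the construction respects rational equivalence.
\end{proof}

\subsection{Reduction to transverse cycles}
The statement which we prove by induction is the following.

\begin{thm}\label{trans}
Let $X\to B$ be any family, and let $U\subset Z(X/B)$ be an open Deligne-Mumford substack of finite type. For every $\alpha\in A_*(B)$, the series $\GW_\mu(\alpha)$ and $\PT_\mu(\alpha)$ match in $A_*(U_\mu)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{trans}]
Let $\mathcal X\to\fE$ be the universal expansion. Let $U\subset Z(\mathcal X/\fE)$ be the locus where every inserted level contains a curve which is not a fiber of the ruling. In fixed degree, $U$ is Deligne-Mumford of finite type. For any stable map or pair, contracting the levels which contain only fibers gives a point of $U$. This identifies the moduli spaces of $X/B$, with their obstruction theories, with those of $\mathcal X/\fE$ over $U$. So it suffices to show that $U\to\Chow(X/B)$ is proper.

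Some multiple of any cycle in $U$ is the image of a relative stable map: cover the components so that all contact orders are equal, and glue. Li's properness theorem \cite{Li} gives a limit of this map over a discrete valuation ring, and contraction gives a limit in $U$. Conversely, the map has a limit over any limit in $U$. That limit is stable as a map to an expansion of $X$, so it is unique and determines the point of $U$.

The equivariant statement follows by applying the result to finite dimensional approximations of the Borel construction.
\end{proof}

\subsection{Fixed local curves}\label{input}
We use the following results of Bryan-Pandharipande \cite{BP} and Okounkov-Pandharipande \cite{OP}. See \cite[Section 5]{MPT} for stable pairs. They concern the $(\C^*)^2$-equivariant residue invariants of a sum of two line bundles over a nonsingular pointed curve, relative to the marked fibers.
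\begin{enumerate}
\item[(L1)] The invariants of the two theories match.
\item[(L2)] The matrix of invariants of $\cO(M)^{\oplus2}$ over $(\PP^1,0,\infty)$ is invertible, with inverse given by $\cO(-M)^{\oplus 2}$.
\item[(L3)] The invariant of $\cO\oplus\cO(-1)$ over $(\PP^1,0)$ with partition $(k)$ is nonzero.
\end{enumerate}
The only cycles fixed by the diagonal $\C^*$ are multiples of the zero section, so (L1) and (L2) also hold for the diagonal action. By deformation and (V4), property (L1) then holds for every rank 2 bundle over a nodal curve.

\section{Singularities of 1-cycles}\label{secinv}

\subsection{Local degrees and slopes}
The {\em local degree} of a transverse cycle $z$ at an interior point is its multiplicity. At a point of a neck, it is the intersection number with the neck on one side. The {\em level} $k$ of $z$ is the largest local degree.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field, or an algebraically closed field. Let $z$ be a transverse cycle over $R$, and let $p$ be a point of local degree $m$ in the closed fiber. Choose a chart at $p$. If $p$ is interior, choose it so that the plane $x=0$ meets the closed fiber of $z$ with multiplicity $m$. The germ of $z$ is finite of degree $m$ over $\Sigma$. It is therefore a map from the germ of $\Sigma$ to the cone $(\A^2)^m/S_m$, given by the power sums
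$$P_j=\sum w^{\otimes j}\,,\qquad 1\le j\le m\,.$$
If $t=0$, these are defined on each side and glue by transversality. The chart is {\em centered} if $P_1=0$, which we can arrange by subtracting $P_1/m$ from $w$.

Over a field, the {\em slope} of $z$ on a side of $p$ with coordinate $x$ is
$$a=\min_j\ \ord_x(P_j)/j\ \in\ \tfrac1{m!}\mathbb Z_{>0}\cup\{\infty\}\,,$$
computed in a centered chart. It is the largest order to which one smooth curve $w=\phi(x)$ approximates all Puiseux branches of $z$. Hence it is independent of the chart. At interior points, $a\ge1$. The slope is infinite exactly when $z$ is, on that side, $m$ times a smooth curve transverse to the neck.

\subsection{The invariant}
Let $z$ have level $k\geq 1$. The points of local degree $k$ form the disjoint union of finitely many {\em isolated points} and a nodal curve $K$, the union of the components of multiplicity $k$. An {\em end} of $K$ is a double point at which $K$ lies on only one side. The rest of $z$ meets $K$ only at ends. A connected component of $K$ is {\em closed} if it has no ends and does not meet $D$.

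Fix a line bundle $L$ on $X$ with positive degree on all components of multiplicity $k$. Define
$$\I(z)=(k,\ c_0,\ c,\ \mathsf a,\ -n,\ n')\,,$$
where
\begin{enumerate}
\item[$\bullet$] $c$ is the $L$-degree of $K$, and $c_0$ is the $L$-degree of its closed components,
\item[$\bullet$] $\mathsf a$ is the sum of all finite slopes at ends and isolated points,
\item[$\bullet$] $n$ is the number of isolated points, of which $n'$ lie on necks.
\end{enumerate}
We order the invariants lexicographically. Since $n'\le n\le k!\,\mathsf a$, this is a well-ordering. Cutting does not increase $\I$. Cutting through an isolated point increases $n$, so it decreases $\I$.

\begin{lem}\label{usc}
The function $\I$ is upper semicontinuous. Suppose $z$ is a cycle over $R$ whose two fibers have the same invariant. Then, after a finite extension of $R$, every point of local degree $k$ in the closed fiber has a centered chart with these properties:
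\begin{enumerate}
\item[(i)] at ends and at isolated double points, $t=0$,
\item[(ii)] on a side of slope $a$, the function $P_j$ is divisible by $x^{\lceil aj\rceil}$, and is zero if $a=\infty$.
\end{enumerate}
\end{lem}

We call such charts {\em adapted}.

\begin{proof}
The invariant is generically constant in irreducible families, so it suffices to compare the generic fiber $z_1$ and the closed fiber $z_0$ of a cycle over $R$. The local description shows that the level of $z_1$ is at most that of $z_0$. Suppose both equal $k$. The limit of $K_1$ is a reduced subcurve of $K_0$. The limit of a closed component is transverse and misses $D$, so it is closed. Thus $c_0$ and $c$ cannot decrease under specialization.

Suppose they are constant, so $K_0$ is the limit of $K_1$. At a point of $K_0$ which is not an end, all centered $P_j$ then vanish identically. At an end, we must have $t=0$. Otherwise the germ of $\Sigma$ would be integral, and the $P_j$ would vanish on both sides.

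At an end or an isolated point, let $f$ be a general linear combination of the components of the $P_j^{\otimes k!/j}$. On a side of finite slope $a$ in the closed fiber, $f$ has order $k!\,a$. Discard the side of infinite slope, if there is one. The zero scheme of $f$ is then finite and flat over $R$. So the finite slopes of the points of $z_1$ of local degree $k$ which specialize to our point have sum at most the sum of its finite slopes. Hence $\mathsf a$ cannot decrease.

If $\mathsf a$ is constant, every isolated point of $z_0$ is the limit of at least one isolated point of $z_1$. So $n$ cannot increase. If $n$ is also constant, the isolated points correspond bijectively. Points on necks specialize to points on necks, so $n'$ cannot decrease. If everything is constant, the isolated points form sections of constant type with constant slopes. Placing the interior ones at $x=0$ gives (i) and (ii).
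\end{proof}

\subsection{The induction}
Theorem \ref{trans} is trivial for the empty cycle. From now on, fix
$$\I=(k,c_0,c,\mathsf a,-n,n')\,.$$
Call an open Deligne-Mumford substack $U\subset Z(X/B)$ of finite type {\em small} if, for some $L$ as above, each of its cycles has level less than $k$ or invariant less than $\I$.

\medskip
\noindent{\bf Induction hypothesis.} {\em Theorem \ref{trans} holds for all small $U$ in all families.}
\medskip

By the Borel construction, it then holds $\C^*$-equivariantly as well. We must prove Theorem \ref{trans} when the largest invariant on $U$ is $\I$. At the start of each level, $L$ may be taken relatively ample. By Lemma \ref{usc}, the conditions defining smallness are open.

For a vector space $A$, consider the quotient of $A((u))\oplus A((\zeta))$ by the matching pairs. This is an exact functor of $A$. We write $\delta$ for the image of the pair $(\GW_\mu,\PT_\mu)$ in the quotient. By exactness, excision and localization apply to $\delta$ as to an ordinary Chow class.

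\section{Two special geometries}\label{seccalc}

\subsection{Families of local curves}

\begin{lem}\label{loccurve}
Suppose $c>0$. Let $C\to T$ be a family of connected pointed nodal curves over a Deligne-Mumford stack, with a relatively ample line bundle of degree at most $c$. If there are no markings, suppose $c_0>0$. Let $\C^*$ scale a rank 2 bundle $N$ on $C$ with nonzero weight. Then the degree $k$ classes of $N\to T$, relative to the marked fibers, match after localization.
\end{lem}

\begin{proof}
We may assume $T$ is integral. The localized classes lie in $A_*(T)[\lambda^{\pm1}]$, where $\lambda$ is the equivariant parameter.

Suppose $k=1$. The stack of $N$-torsors on the fibers of $C$ is smooth over $T$ of relative dimension $-\chi(N)=-\vd$. A torsor with a section is trivial, so the space of degree 1 cycles in the universal torsor is $T$. By dimension, both equivariant classes are scalar series times $[T]$. Pull back to the trivial torsor using (V1). The two classes of $N$ are then scalar multiples of one class, which localizes to the inverse Euler class of $R\Gamma(C,N)$. The scalars match by (L1), applied to a fiber.

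Suppose $k\ge2$ and that there is a marking $p$. Let $N^+=N(Mp)$. Consider a degree $k$ cycle in $N^+$ which is not $k$ times a section. Its components of multiplicity $k$ lie over a proper subcurve of $C$. So such cycles form a small open set, and $\delta$ is supported on the $k$-fold sections. These have relative dimension at most $2M+h^0(N)$, whereas $\vd$ equals $2kM$ plus a constant. Hence $\delta=0$ for $N^+$ when $M$ is large.

The same argument applies to the {\em tube} $N_p\otimes\cO(M)$ over a $\PP^1$-bundle with two markings, since $2kM+2>2M+2$. It also applies to the {\em cap} $N_p\otimes\cO$ with one marking, since $k+1>2$.

Degenerate $C$ to the normal cone of $p$, so that $N^+$ degenerates to the union of $N$ and the tube. By (V1), (V3), and (V4), the localized classes of $N^+$ are obtained from those of $N$ by applying the tube operator. This operator preserves matching. It is the sum of the invertible matrix (L2) and terms which lower the dimension of cycles on $T$. So it is invertible, and its inverse preserves matching. The claim for $N$ follows.

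Finally, suppose $k\geq 2$ and that there is no marking. Base change along $C\to T$ is injective on Chow groups. It provides a marking $p$, after an expansion where $p$ meets a node. The expansion is harmless by (V2). Relative to $N_p$, no cycle has a closed component. Since $c_0>0$, the relative classes match by induction. Gluing on the cap gives the claim.
\end{proof}

\subsection{Curves of maximal tangency}
Let $k\ge2$. In $\PP(1,k,1,1)$, with coordinates $(\ts,\tx,\tw)$, let
$$Q=\{\ts\ne0\}\cup\{\tx\ne0,\ \tw\ne0\}\,.$$
Its boundary is the disjoint union of $D_0=\{\tx=0\}$ and $D_\infty=\{\ts=0\}$. The affine coordinates are $x=\tx/\ts^k$ and $w=\tw/\ts$.

\begin{lem}\label{tangent}
For every locally trivial family with fiber $Q$, the classes of cycles of degree 1 on $D_\infty$ match.
\end{lem}

\begin{proof}
Such a cycle is a reduced irreducible curve on which $w$ has one simple pole. It is the graph of a polynomial $x$ of degree $k$ on a line in the $w$-plane. Let $\nu$ be the partition along $D_0$. The space of these curves with marked zeros of multiplicities $\nu_i$ is irreducible of dimension $3+\ell(\nu)=\vd$. So, in each theory, the class is a scalar series $f_\nu$ times the fundamental class, and $f_\nu$ does not depend on the family. If $\nu\ne(k)$, the general curve has level less than $k$, and the two series $f_\nu$ match by induction.

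Degenerate $Q$ to the normal cone of $D_0$, with parameter $t$. Near the strict transform $\{x/t=0\}$ of $D_0\times\A^1$, replace the coordinate $w_2$ by $w_2/(x/t)$, and do not count this divisor as boundary. Also delete the locus $\tw_2=0$ from $D_\infty$. The general fiber contains no cycle of degree 1 on $D_\infty$, since the linear polynomial $w_2$ cannot be divisible by $x$. By (V1), the class of the special fiber vanishes in both theories.

The special fiber is the union of an open subset of $Q$ with $\cO\oplus\cO(-1)$ over $\PP^1$. Cycles in the second piece are sums of curves $\{w_1=\text{const},\ w_2=0\}$. With partition $\nu$, they form $\A^{\ell(\nu)}$, which has the expected dimension. Its class is a scalar series $g_\nu$ times the fundamental class. The series $g_\nu$ match by (L1), and $g_{(k)}\ne0$ by (L3).

Our lines meet $w_2=0$ in a single point. So, for every $\nu$, the gluing locus is the same irreducible threefold, consisting of the curves on which all zeros of $x$ lie at that point. It has the expected dimension. By (V4),
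$$\sum_\nu b_\nu\, f_\nu\, g_\nu=0$$
in both theories, with the same nonzero constants $b_\nu$. Hence the series $f_{(k)}$ match.
\end{proof}

\section{The weighted degeneration}\label{secdeg}

Let $B$ be integral. Let $U\subset Z(X/B)$ be an open Deligne-Mumford substack of finite type on which the largest invariant is $\I$. After blowing up $B$, we assume that $X$ and $D$ have flat projective compactifications.

\subsection{Weighted structures}
Fix a positive integer $\gamma$ such that $\gamma/a$ is an integer for all $a\in\frac1{k!}\mathbb Z$ with $0<a\le\mathsf a$. A {\em weight} is one of these integers $\gamma/a$, or $0$.

Let $T$ be a scheme over $B\times\A^1$, and let $s$ be the coordinate of $\A^1$. Consider a double chart of $X_T$, weights $\rho$ and $\rho'$, and a factorization $t=s^{\rho+\rho'}t'$. The associated {\em standard algebra} is
\begin{equation}\label{std}
\cR=\frac{\cO_{X_T}[\sigma,\ts,\tx,\ty,\tw]}
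{\big(\sigma\ts-s,\ \ \sigma^\rho\tx-x,\ \ \sigma^{\rho'}\ty-y,\ \ \sigma^\gamma\tw-w,\ \ \tx\ty-t'\ts^{\rho+\rho'}\big)}\,.
\end{equation}
The generators have degrees $-1,1,\rho,\rho',\gamma$. In interior and boundary charts, omit $\ty$ and the relations involving it. In interior charts, we require $\rho\le\gamma$. In boundary charts, we also record the quotient $\cR^D=\cR/(\tx)$. Write $\cR^\circ$ for the algebra on $\Sigma$ obtained by omitting $w$ and $\tw$.

The graded pieces of $\cR$ are coherent and flat over $T$, and $\cR_0=\cO_{X_T}$. The {\em core} is the common zero locus of $s$, $w$, and those of $x,y$ which have positive weight. Away from the core, $\cR=\cO_{X_T}[\sigma^{\pm1}]$. If $s$ is not a zero divisor, $\cR$ is the Rees algebra of the filtration in which $s,x,y,w$ have weights $1,\rho,\rho',\gamma$.

A {\em weighted structure} on $X_T$ is a graded algebra $\cR$, with elements $\sigma,\ts$ and a quotient $\cR^D$, which is \'etale locally standard and whose core is proper over $T$. Where $s\ne0$, there is exactly one. The group $\C^*$ acts by scaling $s$ and $\ts$.

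\begin{lem}\label{alg}
The weighted structures in the closure of the locus $s\ne0$ form an integral algebraic stack, locally of finite type, with affine stabilizers.
\end{lem}

\begin{proof}
The generators and relations of \eqref{std} have degree at most $2k!\,\gamma$. So a weighted structure is determined by finitely many $T$-flat coherent sheaves $\cR_d$ and $\cR^D_d$ on the compactification, with homomorphisms between them and their tensor products. Such data form an algebraic stack, locally of finite type with affine diagonal \cite{Stacks}. Take the reduced closure of the open substack $\{s\neq 0\}=B\times\C^*$. We must show that being standard is an open condition on it. Since cores are proper, we may work near one point of a standard fiber.

Lift the generators $\tx,\ty,\tw$ from that fiber. At a boundary point, lift $\tx$ to the kernel of $\cR\to\cR^D$. Define $x,y,w$ by the relations \eqref{std}. At interior and boundary points they form a chart. The map from its standard algebra to $\cR$ is an isomorphism on the fiber, and hence nearby by flatness.

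At a double point, $x,y,w$ present $X_T$ as a hypersurface in a smooth $T$-scheme. By the same argument, $\cR$ is cut out of the corresponding algebra of the ambient space by one equation of degree $\rho+\rho'$, which lifts the last relation of \eqref{std}. The $\C^*$-equivariant Morse lemma with parameters brings the equation to the form $\tx\ty=g$, with $g$ independent of $\tx$ and $\ty$. Then $X_T$ is given by $xy=\sigma^{\rho+\rho'}g$. Comparing singular loci with a double chart shows that $\sigma^{\rho+\rho'}g$ is a unit times a function $t$ on $T$. Absorb the unit into $\tx$. Since $s$ is not a zero divisor, we obtain $t=s^{\rho+\rho'}t'$ and $g=t'\ts^{\rho+\rho'}$.
\end{proof}

Over a point with $s=0$, the core is the disjoint union of a nodal curve $K$ and isolated points. Assign the slope $\gamma/\rho$ to each side of weight $\rho$. The core then has an invariant, defined as in Section \ref{secinv} with first entry $k$. This invariant is locally constant on $\{s=0\}$. Let
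$$\fB\to B\times\A^1$$
be the open substack where $s\ne0$ or the core has invariant $\I$.

\subsection{The degenerate family}\label{twisted}
Let $Y\subset\Proj\cR$ be the open set where at least one of $\sigma$, $\ts$, and the $\tx,\ty$ of positive weight is nonzero. At an interior point with $\rho=\gamma$, we keep all of $\Proj\cR$. This does not depend on the charts. Over $s\ne0$, we have $Y=X$.

A fiber over $s=0$ consists of an {\em outer part} $\{\ts=0\}$, birational to the fiber of $X$, and a {\em bubble} $\{\sigma=0\}$. They meet along {\em new necks}. The bubble is an $\A^2$-bundle over the orbifold curve $\Proj(\cR^\circ/\sigma)$, except that it is $\PP^3$ over an interior point with $\rho=\gamma$. In that case, a general choice of $\tx$ places any given cycle in such a bundle.

The open set $\ts\ne0$ is a chart in the sense of Section \ref{famdef}, with parameter $t'$ in the double case. Along a new neck, $Y$ is a quotient of $\{\sigma\ts=s\}\times\A^2$ by $\mu_\rho$. This is a double chart if $\gamma/\rho$ is an integer. Otherwise, after renaming variables, it is a {\em twisted chart}
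$$Y_\theta(t)=\big(\{\sigma\ts=t\}\times\A^2\big)/\mu_r\,,\qquad \theta=p/r\in(0,1)\,.$$
Here $\theta$ is the fractional part of $\gamma/\rho$, the fraction $p/r$ is reduced, $t$ is a power of $s$, and $\mu_r$ acts on $(\sigma,\ts,\tw)$ with weights $(-1,1,p)$. The origin is the {\em twisted point}. Away from it, the chart is a family in our earlier sense.

In a twisted chart we put $x=\sigma^r$ and $w=\sigma^p\tw$. Every equivariant change of chart has the form
\begin{equation}\label{change}
x\mapsto(\text{unit})\,x\,,\qquad w\mapsto Aw+b_1x+b_2t^p\,,
\end{equation}
with $A$ invertible and $A,b_1,b_2$ regular. A {\em twisted family} is defined like a family, but allows twisted charts related by \eqref{change}. Transversality and the local degree at a twisted point are defined on the $\mu_r$-cover.

\subsection{Cycles in the degeneration}
Let $W\subset Z(Y/\fB)$ be the open substack of cycles whose image in $X$ lies in $U$ and which, if $s=0$, have degree $k$ over every component of the base curve of the bubble. We compute invariants using the pull-back of $L$.

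\begin{prop}\label{degen}
After shrinking $\fB$, the stack $W$ is Deligne-Mumford of finite type, with $W|_{s\ne0}=U\times\C^*$. Moreover:
\begin{enumerate}
\item[(a)] Over $s=0$, all local degrees on the outer part, including the new necks, are less than $k$. All cycles in $W$ have invariant at most $\I$.
\item[(b)] The closed locus $W_{\max}$ of invariant $\I$ is proper over $U\times\A^1$.
\item[(c)] The $\C^*$-fixed points lie in $W_{\max}$. At each of them there are standard charts in which $\C^*$ scales $\ts$ and fixes the other generators.
\end{enumerate}
\end{prop}

\begin{proof}
Consider an $R$-point of $W$. Near a point of the core, the cycle lies in $\cO(\gamma)^{\oplus2}$ and is finite of degree $k$ over $\Proj\cR^\circ$. The local cohomology of $\cR^\circ$ along the irrelevant ideal lies in negative degrees, as one reads off from \eqref{std}. So the power sums of $\tw$ are elements
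$$\tilde P_j\in\cR^\circ_{j\gamma}\,.$$
The image cycle $z$ in $X$ has power sums $P_j=\sigma^{j\gamma}\tilde P_j$.

\smallskip
{\em Proof of} (a). Work over a field, with $s=0$. The cycle $z$ has local degree $k$ along the core, and slope at least $\gamma/\rho$ on each side of weight $\rho$. The core has invariant $\I$, and $\I(z)\le\I$. So the core is exactly the locus of local degree $k$, and the slopes are exactly $\gamma/\rho$. On a new neck, the $\tilde P_j$ are the power sums of the coefficients of $x^{\gamma/\rho}$ in the Puiseux branches of $z$. These $k$ coefficients are not all equal, since the slope is no larger. This proves the first assertion.

Center the charts, so that $\tilde P_1=0$. The $\tilde P_j$ do not all vanish on any new neck. Hence the components of multiplicity $k$ in the bubble map isomorphically to components of $K$, and the entries $c_0,c$ are at most those of $\I$. If they are equal, then $t'=0$ at every end and the $\tilde P_j$ vanish over $K$.

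Over an end or an isolated point, the degree of $\cO(\gamma)$ on the base curve of the bubble is the sum of the finite slopes of $z$ there. Counting zeros as in Lemma \ref{usc}, the total slope is at most $\mathsf a$. If it equals $\mathsf a$, there is a point of local degree $k$ over each isolated point of the core. It can lie on a neck only if the original point does. So the invariant is at most $\I$. We also obtain the condition for equality:
\begin{itemize}
\item[$(*)$] $t'=0$ at ends and isolated double points. In the bubble, the centered $\tilde P_j$ vanish over $K$. On each remaining component they are constant multiples of a power of $\tx$ (or $\ty$), after a translation of $\tx$ at interior points.
\end{itemize}

\smallskip
{\em Automorphisms.} An automorphism of a weighted structure with $s=0$ changes each generator by a multiple of $\ts$. At a neck it fixes $\tx$ and $\ty$. Indeed, on the chart $\ts=1$, each of them is a unit or the equation of the boundary or of a component, and its leading term is preserved. So the automorphisms are the translations
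\begin{equation}\label{transl}
\tw\mapsto\tw+\ts\,\phi\,,\quad \phi\in(\cR^\circ_{\gamma-1})^{\oplus2}\,,
\qquad\qquad \tx\mapsto\tx+x_0\,\ts^{\rho}\,,
\end{equation}
where the second occurs only at isolated interior points. They form a unipotent group.

A translation which fixes $\tx$ and $\tilde P_1$ is trivial. Suppose a one-parameter group of translations moves $\tx$ and preserves the cycle. Then the centered $\tilde P_j$ are constant in $\tx$ on the bubble. They vanish on the new neck, contrary to (a). So $W\to U\times\A^1$ is representable.

\smallskip
{\em Proof of} (b). Let $(z,s)$ be an $R$-point of $U\times\A^1$ whose generic point lifts to $W_{\max}$. Both fibers of $z$ have invariant $\I$. Take the adapted charts of Lemma \ref{usc}, with weights $\gamma/a$, and with $t'=0$ at ends and isolated double points. Their standard algebras over the polynomial ring $R[s]$ are Rees algebras.

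On a side of slope $a$, the curves $w=0$ of two adapted charts agree modulo $x^{\lceil a\rceil}$, since both approximate $z$ to order $a$. The coordinate $x$ changes by a unit at a neck, and within the ideal $(x,w)$ at an isolated interior point, where $\rho\le\gamma$. So the filtrations agree, and the algebras glue to a weighted structure. By Lemma \ref{usc}(ii), the constant cycle $z$ lifts to it and satisfies $(*)$. Specializing $s$ gives a {\em canonical lift} of $(z,s)$ to $W_{\max}$.

Now take any lift of $(z,s)$ to $W_{\max}$, over $R$ or over its fraction field. Center its charts by subtracting $\tilde P_1/k$ from $\tw$. Apply Lemma \ref{usc} on $Y$. It shows that $t'=0$ at ends and isolated double points, and that the isolated interior points form sections in $\ts\ne0$. Translate these sections to $\tx=0$. The resulting charts $x,y,w$ of $X$ are adapted to $z$. So the weighted structure is locally the canonical one.

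The cycles also agree. This is clear if $s\ne0$ in $R$. If $s=0$, the restriction of $\tilde P_j$ to the outer part is determined by $z$, and by $(*)$ its restriction to the bubble is determined by its values on the new necks. The local isomorphisms are unique by \eqref{transl}, so they glue. Every lift is thus uniquely isomorphic to the canonical one, which is the valuative criterion.

Canonical lifts can be formed in families over a finite stratification of the locus $\I(z)=\I$ in $U$. So $W_{\max}$ is quasi-compact. Replace $\fB$ by an invariant open substack of finite type containing $B\times\C^*$ and the image of $W_{\max}$. This proves (b).

\smallskip
{\em Proof of} (c). At a fixed point, $s=0$ and a cover of $\C^*$ acts on $\cR$. The action is trivial on $\cO_X$, since $U$ is Deligne-Mumford. Replace $\tx,\ty,\tw$ by their invariant parts. Homogeneity of the last relation of \eqref{std} forces $t'=0$ whenever $\rho+\rho'>0$. Invariance of the cycle means that the $\tilde P_j$ do not involve $\ts$. So $(*)$ holds.
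\end{proof}

\section{Removing the twisted points}\label{secuntw}

We have not defined virtual classes for twisted families. Instead, we modify $W$ properly so that the cycles avoid the twisted points.

\begin{prop}\label{untwist}
There are an integral stack $\fB'\to\fB$, a family $Y'\to\fB'$ with a map to $Y$, and an open substack $W'\subset Z(Y'/\fB')$, all $\C^*$-equivariant, such that:
\begin{enumerate}
\item[(a)] $\fB'\to\fB$ is an isomorphism over $s\ne0$, and its relative stabilizers are diagonalizable,
\item[(b)] $Y'\to Y\times_{\fB}\fB'$ is an isomorphism away from the twisted points, and over them all local degrees of cycles in $W'$ are less than $k$,
\item[(c)] $W'\to W$ is proper of Deligne-Mumford type.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose the local degrees at twisted points are at most $m$, where $1\le m<k$. We construct a new twisted family in which they are less than $m$. After at most $k-1$ steps, the cycles avoid the twisted points, which we then delete. The construction is canonical and local, so we describe it in a chart $Y_\theta(t)$. The denominator of $\theta$ may be assumed to be at most $k$, since this holds for the slopes of cycles of level $k$.

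\smallskip
{\em The base.} Let $1=\theta_0>\theta_1>\dots>\theta_N=0$ be the reduced fractions $\theta_h=p_h/r_h$ in $[0,1]$ with denominator at most $k$. Consider the cone
$$\Big\{\,(l,l_0,\ldots,l_N)\in\mathbb R_{\ge0}^{N+2}\ \Big|\ \sum_hl_h\,(r_h,p_h)=l\,(r,p)\,\Big\}\,.$$
A point of the cone is a concave broken line $\varphi$ in the $(\xi,\eta)$-plane from $(0,0)$ to $l(r,p)$, with edges $l_h(r_h,p_h)$. Call the straight segment between these points the {\em chord}. Let $\Pi$ be the polygon between the chord and $\varphi$.

Let $\mathbb V$ be the affine toric variety of the cone, with torus $\mathbb T$ and monomials $t,t_h$ corresponding to $l,l_h$. Make the base change $[\mathbb V/\mathbb T]\to[\A^1/\C^*]$ given by $t$, and keep the closure of the locus $t\ne0$.

\smallskip
{\em The family.} For a character $\chi$ of $\mathbb T$, assign to the monomial $\chi\,x^iw^J$ the function
$$\mathrm{val}=\langle\chi,\varphi\rangle+i\xi+|J|\eta\,.$$
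The coordinate ring of $Y_\theta(t)$ over $\mathbb V$ is spanned by the monomials with $\mathrm{val}\ge0$ on the chord for all $\varphi$. Let $\mathfrak a_d$ be the ideal spanned by those with
$$\mathrm{val}\ \ge\ d\,(\eta-\theta\xi)\quad\text{on }\Pi\,,\ \text{for all }\varphi\,.$$
For given $i$, $J$, and $d$, the inequality need only be tested at one vertex, determined by the slopes. So $\mathfrak a_d$ is flat over $\mathbb V$. On $\Pi$, both $x$ and $t^p$ have $\mathrm{val}\ge\eta$. So $\mathfrak a_d$ is preserved by the changes of chart \eqref{change}.

For divisible $d$, the ideal $\mathfrak a_d$ contains powers of $\sigma$, $\ts$, and $\tw$. Hence $\Proj\bigoplus_d\mathfrak a_d$ is isomorphic to $Y_\theta(t)$ away from the twisted point. For each edge of $\varphi$, it has an open subset whose ring is spanned by the monomials with $\mathrm{val}\ge0$ on that edge. After dividing $x$ and $w$ by characters, this subset is $Y_{\theta_h}(t_h)$. It is a double chart if $\theta_h$ is $0$ or $1$.

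The new family is the union of these charts with the complement of the twisted point. Its changes of chart again have the form \eqref{change}. Over a point of the base, the charts form an orbifold $\A^2$-bundle over a chain of curves, with one node for each $h$ such that $t_h=0$. We say the point is {\em straight} if $t_h\ne0$ for all $\theta_h\ne\theta$. Over straight points nothing has changed.

\smallskip
{\em The cycles.} Among the cycles whose image lies in the previous open substack, take those for which
\begin{enumerate}
\item[(i)] the base point is straight, or the degree over the chain is $m$,
\item[(ii)] the local degree at every twisted point is less than $m$.
\end{enumerate}
Both conditions are open. All local degrees over the old twisted point are at most $m$.

\smallskip
{\em Properness.} Let $z$ be an old cycle over $R$. If its local degree at the twisted point of the closed fiber is less than $m$, it has exactly one lift, which is straight. Suppose the local degree is $m$. The power sums of the germ have expansions
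$$P_j=\sum_{i\in\mathbb Z}c_{ij}\;t^{\max(0,\,pj-ri)}\,x^i\,,\qquad 1\le j\le m\,.$$
Let $\chi_{ij}$ be the monomial on $\mathbb V$ corresponding to the linear function
$$\max_{\varphi}\,(j\eta-i\xi)-\max_{\text{chord}}\,(j\eta-i\xi)$$
on the cone. It equals 1 unless $0<i<j$. A lift of $z$ consists of a point of $[\mathbb V/\mathbb T]$ over $t$ and factorizations $c_{ij}=\chi_{ij}c'_{ij}$, where the $c'_{ij}$ are the coefficients of the power sums on the chain. They are subject to the closed condition of satisfying the equations of $(\A^2)^m/S_m$, and to (ii). Condition (ii) says that, for each $0<\theta_h<1$, the element $t_h$ and the $c'_{ij}$ with $i/j=\theta_h$ do not all vanish.

Consider the stack of all $(v,c')$ satisfying (ii), modulo $\mathbb T$, where $v\in\mathbb V$ and $0<i<j\le m$. It suffices to show that its map to the stack of all $(t,c)$ is proper of Deligne-Mumford type. The map is toric. So we need only check that the valuations of $t$ and of the $c_{ij}$ determine a unique broken line $\varphi$. Each nonzero term of $P_j$ gives a line, the graph of $1/j$ times its valuation. The broken line must lie below all these lines, and each of its edges of fractional slope must lie on one of them. There is exactly one such $\varphi$: the lower envelope of these lines together with $\eta=\xi$ and $\eta=pl$.
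\end{proof}

\section{Proof of Theorem \ref{trans}}\label{secproof}

\subsection{The residue formula}
Let the largest invariant on $U$ be $\I$. By Section \ref{conv}, we may assume that $B$ is nonsingular and connected and that $\alpha=[B]$. Cutting does not increase the invariant. So, by (V4), we may also assume that the general fiber of $X$ is nonsingular.

Apply Propositions \ref{degen} and \ref{untwist}. Let $\fM\to\fB'$ be the base of an equivariant regular model of $Y'$. It is nonsingular of dimension $\dim B+1$. Put
$$\mathcal W=W'\times_{\fB'}\fM\,,$$
and let $\mathcal W_{\max}$ be the preimage of $W_{\max}$. We suppress the subscript $\mu$. By the two Propositions:
\begin{enumerate}
\item[$\bullet$] $\mathcal W$ is Deligne-Mumford, and $\mathcal W\setminus\mathcal W_{\max}$ is small,
\item[$\bullet$] $\mathcal W_{\max}$ contains all $\C^*$-fixed points,
\item[$\bullet$] $\epsilon:\mathcal W_{\max}\to U\times\A^1$ is proper.
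\end{enumerate}
By induction and excision, the equivariant class $\delta$ of $Y'/\fM$ is the push-forward of a class $\delta'$ on $\mathcal W_{\max}$. Since $\fM$ is proper and birational over $B\times\C^*$ where $s\ne0$, the class
$$\epsilon_*\delta'\quad\text{with coefficients in}\quad A^{\C^*}_*(U\times\A^1)=A_*(U)[\lambda]$$
has constant term $\delta_U$, the class which we wish to prove zero. Here $\lambda$ is the weight of $\A^1$.

By the localization theorem \cite{Kr}, $\delta$ is a sum of contributions $\delta_F$ from the connected components $F$ of the fixed locus. The class $\delta'$ has the same contributions, since $\mathcal W$ and $\mathcal W_{\max}$ have the same fixed locus. Pushing forward gives $\epsilon_*\delta'=\lambda\sum_F\epsilon_*\delta_F$. Therefore
\begin{equation}\label{residue}
\delta_U=\sum_F\epsilon_*\big(\text{coefficient of }\lambda^{-1}\text{ in }\delta_F\big)\,.
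\end{equation}
The coefficient in \eqref{residue} is the part of $\delta_F$ of dimension $\dim B+\vd$. We will show that it vanishes for every $F$.

After passing to a cover of $\C^*$, the component $F$ maps to a component $\fM^F$ of the stack of $\C^*$-fixed points of $\fM$. This stack is nonsingular and representable over $\fM$, and $\C^*$ acts on the fibers of $Y'$ over it. Let $\mathcal N$ be the moving part of the tangent complex of $\fM$. The moduli spaces over $\fM$ and over $\fM^F$ have the same fixed loci over $F$, and their obstruction theories differ by $\mathcal N$. By virtual localization \cite{GP,AKLPR},
$$\delta_F=\delta_F^\flat/e(\mathcal N)\,,$$
where $\delta^\flat_F$ is the contribution of $F$ for the family over $\fM^F$.

Every neck parameter of nonzero weight vanishes on $\fM^F$. This applies to $t'$ at the ends and the isolated double points of the core. Cutting does not change the stabilizers of cycles. So the cycle spaces of the cut families below are Deligne-Mumford near the image of $F$.

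\subsection{Cores which contain a curve}
Suppose $c>0$. This is always the case if $k=1$. Cut the family over $\fM^F$ at the ends. The part of the bubble over $K$ becomes a separate piece. It is an affine bundle over $K$ whose fibers are scaled by $\C^*$, hence a vector bundle.

Near the image of $F$, cycles in the remaining piece have no component of multiplicity $k$. Their stabilizers are finite, since automorphisms in $\fM^F$ preserve the zero section of the vector bundle. So the classes of the remaining piece match by induction. Localize them, which gives matching classes on Deligne-Mumford stacks. Over these stacks, apply Lemma \ref{loccurve} to the connected components of $K$, after labeling them by a finite \'etale cover. By (V3) and (V4), $\delta_F^\flat=0$.

\subsection{Cores which contain a double point}
Suppose $c=0$ and that an isolated point of the core is a double point. Cut the corresponding neck $t'=0$ of the bubble. This lowers the invariant of the cycles in $F$. By induction and (V4), $\delta_F^\flat=0$.

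\subsection{Interior and boundary points}
In the remaining case, $k\ge2$ and the core consists of interior and boundary points. For such a point, write its slope as a reduced fraction $a=p/r$. Put $b=\lceil a\rceil$. Put $\varepsilon=1$ for an interior point and $\varepsilon=0$ for a boundary point.

The translations \eqref{transl} at the point form a group of dimension $2b+\varepsilon$. Let $\tau$ be the sum of these numbers over the core. By Proposition \ref{untwist}(a), the only infinitesimal automorphisms in $\fM$ of nonzero weight are translations. Since $s$ is a nonzero function of nonzero weight, at least one deformation has nonzero weight. So $\mathcal N$ has rank at least $1-\tau$, and
\begin{equation}\label{dimfix}
\dim\fM^F\le\dim B+\tau\,.
\end{equation}

Over $\fM^F$, cut all necks which separate a component with trivial action from a component with nontrivial action. The result is a disjoint union $Y^{\rm fix}\sqcup Y^{\rm mov}$. The outer part lies in $Y^{\rm fix}$, and the bubbles lie in $Y^{\rm mov}$.

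Suppose first that every point of the core is a boundary point of slope $1/k$. Then the cycles avoid the twisted points, $Y^{\rm mov}$ is a union of copies of $Q$, and the degree on each $D_\infty$ is 1. The cycles in $Y^{\rm fix}$ have level less than $k$. So $\delta_F^\flat=0$ by Lemma \ref{tangent} and induction.

In all other cases we count dimensions. Fix a partition at the cut and a point of $F$. Let $d$ be the dimension, at that point, of the space of $\C^*$-invariant cycles with marked contact points in the fiber of $Y^{\rm mov}$.

\begin{lem}\label{count}
If some point of the core is not a boundary point of slope $1/k$, then
$$\vd(Y^{\rm mov})-d>\tau\,.$$
\end{lem}

\begin{proof}
Start from the charts of Proposition \ref{degen}(c). All later charts are monomial in them. So, on every component, $\C^*$ acts by scaling $x$ and $w$, with the same weight on $w_1$ and $w_2$. On a component with nontrivial action, an invariant irreducible transverse curve is either the {\em axis} $w=0$ or the closure of an orbit. Orbits move in families of dimension at most 2.

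Consider a component of $Y^{\rm mov}$ created in Section \ref{secuntw}, between edges of slopes $\theta>\theta'$. Its orbits have the form $x=v^{r'}$, $w=w_0\,v^{p'}$, where $p'/r'$ is determined by the action. If $\theta$ is fractional, condition (ii) forces $p'/r'=\theta$, and likewise for $\theta'$. So they are not both fractional.

If neither is fractional, the component is $\cO(1)^{\oplus2}$ over $(\PP^1,0,\infty)$, and every curve has $\kappa\ge2$. Otherwise, by symmetry, assume that $\theta$ is fractional and $\theta'=0$. The orbits have $\kappa=2p'\ge2$. They avoid the twisted point, so later steps do not affect them. If the axis occurs in the cycle, later steps make it end on an edge of integer slope at most $\theta$, hence of slope 0. Its normal bundle is then trivial, and $\kappa=0$. Thus these components contribute nonnegatively to $\vd(Y^{\rm mov})-d$.

Now consider the bubble over a point of the core. The cycle in it consists of $e\ge1$ curves
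$$x=v^r\,,\qquad w=w_0\,v^p\,,$$
counted with multiplicity, together with the axis with multiplicity $k-re$. If $r>1$, we require $w_0\ne0$. If $r=1$, we allow $w_0=0$, so $e=k$. Each of the $e$ curves has $\kappa=2p+\varepsilon r$. Distinct ones meet the outer part at distinct points, so each supplies a contact point of the cut.

If $k>re$, the axis has normal bundle $\cO(b-1)^{\oplus2}$ by the argument above, so $\kappa\ge0$. In that case the cycle also joins the bubble to the outer part over the twisted point. This supplies a further contact point of the cut. Let $\iota=1$ if $k>re$, and $\iota=0$ otherwise. Let $\nu$ be the part of $\mu$ at our point, which is empty at an interior point. The point contributes at least
$$E=(2p+\varepsilon r-1)\,e+\iota+\ell(\nu)$$
to $\vd(Y^{\rm mov})-d$. We compare $E$ with $2b+\varepsilon$.

If $r=1$, then $p=b$ and $e=k\ge2$. At an interior point, $E\ge4b>2b+1$. At a boundary point, $E\ge4b-1>2b$.

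If $r\ge2$, then $p\ge r(b-1)+1\ge2b-1$. At an interior point, $b\ge2$, so $E\ge4b-1>2b+1$. At a boundary point,
$$E\ge2p\ge4b-2\ge2b\,.$$
Equality forces $p=e=1$ and $\iota=0$, so $r=k$ and $a=1/k$.
\end{proof}

We apply Lemma \ref{count} to each theory separately. The action on $Y^{\rm fix}$ is trivial, so its class does not involve $\lambda$. That class has dimension $\dim\fM^F+\vd(Y^{\rm fix})$. Apply the operation of $Y^{\rm mov}$ to it and localize. The result is supported on invariant cycles. Near the image of $F$, these have relative dimension less than $\vd(Y^{\rm mov})-\tau$. So all coefficients have dimension less than
$$\dim\fM^F+\vd(Y^{\rm fix})+\vd(Y^{\rm mov})-\tau\,.$$

The cut necks are pointwise fixed. If there are $\ell$ contact points on them, gluing lowers all dimensions by $2\ell$, and
$$\vd=\vd(Y^{\rm fix})+\vd(Y^{\rm mov})-2\ell\,.$$
Division by $e(\mathcal N)$ does not raise dimensions. By \eqref{dimfix}, every coefficient of the contribution of $F$ has dimension less than $\dim B+\vd$. So $F$ contributes nothing to \eqref{residue}.

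All terms of \eqref{residue} vanish, and $\delta_U=0$. This completes the induction, and with it the proofs of Theorems \ref{trans} and \ref{main}. \qed

\end{document}
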